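\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amsthm,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Adv}{\textsc{Simulate}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Straight Skeletons, Motorcycle Graphs, Shared Halving, and Random Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the straight skeleton of a simple polygon with $n$ vertices in general position can be computed in $O(n\log^5 n)$ expected time on the real RAM. The best previous bound was $O(n^{4/3+\eps})$, due to Vigneron and Yan (2014). Near-linear time was known only for coordinates of bounded precision and for special classes of polygons.

The bottleneck is the motorcycle graph, for which the previous algorithm answers many separate halving queries by range searching. We replace these queries by one search that all motorcycles share. In loose analogy with an amortization idea of Chan and Zheng, we steer this search by a common set of active candidates and measure its progress by the logarithm of their number. Our candidates are never listed, but they can be sampled quickly.

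For polygons with $\eta$ holes, the same method takes $O(n\sqrt{\eta+1}\log^5 n)$ expected time.
\end{abstract}

\section{Introduction}

Let the edges of a polygon move inward at unit speed, each staying parallel to itself. The paths of the vertices form the \emph{straight skeleton}, introduced by Aichholzer, Aurenhammer, Alberts, and G\"artner~\cite{AAAG} in 1995. It is a standard tool for offsetting polygons and for constructing roofs. Its close relative, the medial axis of a simple polygon, can be computed in linear time~\cite{CSW}. For the straight skeleton, progress has come as a sequence of fractional exponents.

Eppstein and Erickson~\cite{EE} gave the first subquadratic algorithm, with running time $O(n^{17/11+\eps})$. They also isolated the main difficulty in a separate problem. Motorcycles ride along straight lines at constant speeds and leave tracks, and a motorcycle stops when it reaches the track of another. The final tracks form the \emph{motorcycle graph}. Cheng and Vigneron~\cite{CV} computed this graph in $O(n^{3/2}\log n)$ time and reduced the straight skeleton to it, by launching one motorcycle from each reflex vertex. Vigneron and Yan~\cite{VY} then reached $O(n^{4/3+\eps})$. Cheng, Mencel, and Vigneron~\cite{CMV} made the reduction deterministic and near-linear, even for polygons with holes. The bounds in this line of work assume a nondegenerate polygon.

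Near-linear algorithms exist in restricted settings. Monotone polygons take $O(n\log n)$ time~\cite{BHHKP}. Simple polygons whose coordinates are rationals with $O(\log n)$ bits take $O(n\log^3 n)$ expected time~\cite{VY}. For arbitrary real coordinates, the exponent $4/3$ has, to our knowledge, not been improved.

\paragraph{Main new result.}
We compute the motorcycle graph, and hence the straight skeleton, of a simple polygon in general position in $O(n\log^5 n)$ expected time. The algorithm is Las Vegas, and its running time does not depend on the precision of the input.

\paragraph{Significance.}
The result determines the complexity of the problem up to logarithmic factors. It also separates the problem from the range searching tasks that produced the exponent $4/3$. Those tasks are relatives of Hopcroft's problem, for which $n^{4/3}$ is a long-standing barrier~\cite{CZ}.

\paragraph{Difficulty of halving.}
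Vigneron and Yan draw tentative tracks ahead of the motorcycles and keep them free of crossings. When a tentative track gets in the way, it is cut back to a point that roughly halves the number of crossings with the other motorcycles' lines. For bounded precision the midpoint is good enough. For real coordinates, finding such a point is a range searching query among all $n$ lines, and a polygon around the lines does not make it easier.

\paragraph{First ingredient: a shared potential.}
Our measure of progress is in the spirit of an idea from Chan and Zheng's work on Hopcroft's problem~\cite{CZ}, which in turn extends Fredman's sorting technique~\cite{Fre}. When many searches concern values derived from one input, they need not be balanced individually. One keeps a common set of \emph{active} candidates, chooses steps that are balanced for that set, and pays for them with the drop in the logarithm of its size.

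In~\cite{CZ} the candidates are cells of a high-dimensional arrangement, which can be manipulated only in a decision tree or for tiny inputs. We know of no reduction from motorcycle graphs to tiny instances. Our candidates are different, and their number bounds the recursion depth. In Section~\ref{sec:search}, all motorcycles share one recursive partition of the time axis. The active candidates are the crossings that the current drawing has not yet ruled out.

\paragraph{Second ingredient: sampling the candidates.}
There can be quadratically many active candidates. However, each of them involves one of a few unresolved motorcycles, and the rest of the drawing has no crossings. In Section~\ref{sec:split} we use this to find approximate medians by ray shooting in random samples of the drawing. The samples are reused throughout the algorithm. To justify the reuse, we arrange that the state at any recursive call is determined by only $O(\log^2 n)$ bits besides the input.

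Noncrossing tentative tracks, their storage in a dynamic ray shooting structure, and the charging of work to crashes all come from Vigneron and Yan~\cite{VY}. Splitting an implicit set of crossings by sampling is familiar from slope selection~\cite{Mat91}, and estimating a count from geometrically thinned samples is familiar from approximate range counting~\cite{AH}.

\paragraph{Applications.}
Sections~\ref{sec:var} and~\ref{sec:app} give the following expected time bounds for straight skeletons of polygons in general position:
\begin{itemize}
\item $O(n\log^5 n)$ for a simple polygon;
\item $O(n\sqrt{\eta+1}\log^5 n)$ for a polygon with $\eta$ holes, which improves on $O(n^{4/3+\eps})$ for all $\eta\le n^{2/3}$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Let $P$ be a polygon with $n$ vertices, simple until Section~\ref{sec:var}. There are $r$ motorcycles, where $2\le r\le n$. Motorcycle $i$ leaves a point of $\partial P$ at time $0$ and moves into the interior with constant velocity. Let $p_i(t)$ be its position at time $t$ if nothing stops it, and let $\omega_i$ be the first positive time with $p_i(\omega_i)\in\partial P$. Its \emph{chord} is $\{p_i(t):0<t<\omega_i\}$. We write $p_i[x,y)$ for the part of the chord with times in $[x,y)$; this part may be empty.

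If the chords of $i$ and $j$ meet, $t_{ij}$ denotes the time at which $i$ is at the meeting point. Every statement about $t_{ij}$ refers only to such pairs. We assume \emph{general position}: the starting points are distinct, two chords share at most one point, and the times $t_{ij}$ are distinct over all ordered pairs. Let $\T$ be the set of these times, so $|\T|<r^2$.

The \emph{crash time} of $i$ is
\begin{equation}\label{eq:crash}
\delta_i=\min\{t_{ij}:\ t_{ji}<t_{ij}\text{ and }t_{ji}<\delta_j\},
\end{equation}
where $\min\emptyset=\infty$. Scanning $\T$ in increasing order determines these values uniquely. The motorcycle graph consists of the tracks $p_i[0,\delta_i)$, so $\delta_i=\infty$ means that $i$ reaches the boundary. By~(\ref{eq:crash}), applied to the motorcycle that arrives later,
\begin{equation}\label{eq:disjoint}
t_{ij}<\delta_i\quad\Longrightarrow\quad \delta_j\le t_{ji}.
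\end{equation}

A \emph{drawing} is a vector $h\in[0,\infty]^r$. It draws the segment $p_i[0,h_i)$ for each $i$, and we call $h_i$ the \emph{horizon} of $i$. A pair $\{i,j\}$ is a \emph{conflict} of $h$ if $t_{ij}<h_i$ and $t_{ji}<h_j$. A drawing without conflicts is \emph{plane}.

We use two known tools.

\begin{lemma}[Goodrich and Tamassia~\cite{GT}]\label{lem:GT}
A connected planar subdivision with at most $N$ edges can be maintained under insertions and deletions of vertices and edges that keep it connected, with ray shooting queries, in $O(\log^2N)$ time per operation.
\end{lemma}

\begin{lemma}[Bentley and Ottmann~\cite{BO}]\label{lem:BO}
Given $s$ segments and a number $z$, in $O((s+z)\log(s+1))$ time we can either list all their crossings or find more than $z$ of them.
\end{lemma}

The second lemma is the usual plane sweep, stopped early. For the first, note that every drawn segment is attached to $\partial P$. Hence $\partial P$ together with \emph{any subset} of a plane drawing is a connected subdivision. For a fixed subset of the motorcycles we therefore have two primitives, each taking $O(\log^2n)$ time after $O(n\log^2n)$ preprocessing:
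\begin{itemize}
\item An \emph{update} changes one horizon, provided that the drawing stays plane.
\item A \emph{shot} along $p_i[x,y)$, where $x\ge h_i$, returns the stored $j$ with the smallest $t_{ij}\in[x,y)$ among those with $t_{ji}<h_j$, if there is one.
\end{itemize}
Half-open ends are represented by shortening segments by a symbolic infinitesimal. Shooting again from just beyond each hit lists $z$ hits with at most $z+1$ shots. All the $\omega_i$ are found at the start by ray shooting in $P$.

\section{A Shared Search over Time}\label{sec:search}

\subsection{Framework}

We maintain one global plane drawing $h$. A call $\Adv(a,C)$ receives a time $a$ and a finite set $C$ of \emph{checkpoints}, all larger than $a$, with $\infty\in C$. Put $b=\min C$. The call simulates the time interval $I=[a,b)$.

Within this call, $i$ is \emph{dead} if $\delta_i<a$ and \emph{alive} otherwise. The drawing $h$ is \emph{ready} for $(a,C)$ if it is plane, $h_i=\delta_i$ for every dead $i$, and $h_i\in\{a\}\cup C$ for every alive $i$. In a ready drawing, the dead motorcycles are recognized by $h_i<a$.

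We specify exactly which drawing the call must return. A time $c$ is \emph{safe for $i$ at time $b$} if there is no $j$ with
\[ t_{ij}<c\quad\text{and}\quad t_{ji}<\min(\delta_j,b). \]
In words, $p_i[0,c)$ avoids the true tracks laid by other motorcycles before time $b$. Define the drawing $F_C(h)$ by
\[
F_C(h)_i=\begin{cases}
\delta_i&\text{if }\delta_i<b,\\
\max\{c\in C:\ c\le\max(h_i,b),\ c\text{ safe for $i$ at time }b\}&\text{otherwise.}
\end{cases}
\]

\begin{lemma}\label{lem:F}
If $h$ is ready for $(a,C)$, then $F_C(h)$ is well defined and plane.
\end{lemma}
\begin{proof}
If $\delta_i\ge b$, then $b$ is safe for $i$ at time $b$ by~(\ref{eq:disjoint}). So $f=F_C(h)$ is well defined. Observe that
\begin{equation}\label{eq:past}
\text{for }t<b:\qquad t<f_j\iff t<\delta_j .
\end{equation}
Suppose $\{i,j\}$ is a conflict of $f$. If $t_{ji}<b$, then $t_{ji}<\min(\delta_j,b)$. This contradicts~(\ref{eq:disjoint}) when $\delta_i<b$, and contradicts the safety of $f_i$ otherwise. By symmetry, both $t_{ij}$ and $t_{ji}$ are at least $b$. Then $f_i,f_j>b$, so $f_i\le h_i$ and $f_j\le h_j$. This makes $\{i,j\}$ a conflict of $h$, which is impossible.
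\end{proof}

The call $\Adv(a,C)$ has four steps.
\begin{enumerate}
\item \emph{Extend.} Take the motorcycles that have horizon $a$ on entry, in increasing order of index. For each such $i$, shoot along $p_i[a,b)$.
\begin{itemize}
\item If nothing is hit, set $h_i=b$. We say that $i$ \emph{advances}.
\item If $j$ is hit, we say that $i$ is \emph{blocked} by $j$. If moreover $t_{ji}\ge a$, save $g_j=h_j$ and set $h_j=a$. We say that $j$ is \emph{recalled}.
\end{itemize}
Let $h^1$ be the resulting drawing. Let $S=\{i:h^1_i=a\}$, which is the set of blocked and recalled motorcycles. The segments $p_i[a,b)$ for $i\in S$ are the \emph{probes}. Let $e$ be the drawing obtained from $h^1$ by raising the horizons in $S$ to $b$. We do not store $e$.

\item \emph{Base case.} If $e$ has fewer than $16$ conflicts, list them, change the drawing to $F_C(h^1)$, and go to step~4.

\item \emph{Recurse.} Otherwise choose one or two \emph{splitters} in $\T\cap I$. They cut $I$ into nonempty intervals $[a_0,a_1),\ldots,[a_{k-1},a_k)$, where $a_0=a$, $a_k=b$, and $k\le3$. For $u=1,\ldots,k$, call $\Adv(a_{u-1},C_u)$, where $C_u=C\cup\{a_u,\ldots,a_k\}$.

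\item \emph{Restore.} For each $j$ recalled in step~1 whose horizon is now $b$, shoot along $p_j[b,g_j)$. Let $x=t_{jl}$ if some $l$ is hit, and $x=g_j$ otherwise. Set $h_j$ to the largest checkpoint in $C$ that is at most $x$.
\end{enumerate}
The algorithm is the call $\Adv(0,\{\infty\})$ with all horizons initially $0$. The choice of splitters is left to Section~\ref{sec:split}.

A motorcycle recalled in step~1 has $g_j>t_{ji}\ge a$. So it is alive, $g_j\ge b$, and it is recalled at most once in that step. Note also that
\begin{equation}\label{eq:e}
e_i=\max(h^1_i,b)\ \text{ for alive }i,\qquad e_i=\delta_i\ \text{ for dead }i.
\end{equation}

Since $h^1$ is plane, every conflict of $e$ lies on a probe. A conflict is \emph{mixed} if it is a crossing of a probe with a segment of $h^1$. Otherwise it is a crossing of two probes, and we call it a \emph{probe conflict}. The test in step~2 thus needs $O(|S|)$ shots and one sweep, both stopped after $16$ conflicts.

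\begin{lemma}\label{lem:correct}
Suppose a call starts with a ready drawing $h$. For any choice of splitters, the following hold.
\begin{enumerate}
\item[(a)] Throughout the call the drawing is plane, dead horizons do not change, and the horizon of $i$ is at most $\max(h_i,b)$.
\item[(b)] Each recursive call starts with a ready drawing. The $u$-th one, if it returns, leaves the drawing $F_{C_u}(h^1)$.
\item[(c)] If the call returns, it leaves the drawing $F_C(h)$.
\end{enumerate}
In particular, the top call leaves $h=\delta$.
\end{lemma}
\begin{proof}
We use induction on the depth of the executed recursion. Step~1 keeps the drawing plane, so $h^1$ is ready for $(a,C)$.

\emph{Step 2.} By~(\ref{eq:e}), $e_j\ge\min(\delta_j,b)$ for all $j$. If $i$ crashes into the track of $j$ at a time $t_{ij}\in I$, then $t_{ij}<b\le e_i$ and $t_{ji}<\min(\delta_j,b)$. So $\{i,j\}$ is a conflict of $e$. We can therefore find all crashes in $I$ by applying~(\ref{eq:crash}) to the listed conflicts in order of time.

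Similarly, any $j$ that makes a time $c\le e_i$ unsafe for $i$ at time $b$ forms a conflict of $e$ with $i$. Thus the list determines $F_C(h^1)$. This drawing differs from $h^1$ only on $S$ and on the at most $30$ motorcycles in the list. We perform the decreases first and the increases afterwards, so the drawing stays plane.

\emph{Step 3.} The drawing $h^1$ is ready for $(a,C_1)$, so the first call leaves $F_{C_1}(h^1)$. Suppose the $u$-th call leaves $f=F_{C_u}(h^1)$, where $u<k$. By Lemma~\ref{lem:F}, $f$ is ready for $(a_u,C_{u+1})$, so the next call leaves $F_{C_{u+1}}(f)$. We claim that this equals $F_{C_{u+1}}(h^1)$.

Consider $i$ with $\delta_i\ge a_{u+1}$ and a checkpoint $c\in C_{u+1}$ that exceeds $a_{u+1}$ and is safe for $i$ at time $a_{u+1}$. If $c\le f_i$, then $c\le h^1_i$, because $f_i\le\max(h^1_i,a_u)$. Conversely, if $c\le h^1_i$, then $c\le f_i$, because $c$ is also safe at time $a_u$. This proves the claim and~(b). Since $C_k=C$, step~3 also ends with $F_C(h^1)$.

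\emph{Step 4.} The drawings $F_C(h^1)$ and $F_C(h)$ can differ only at a recalled $j$ with $\delta_j\ge b$ and $g_j=h_j>b$. For such $j$, the first drawing has horizon $b$. Suppose all horizons restored so far have their values from $F_C(h)$, and consider the shot along $p_j[b,g_j)$.

It cannot hit a segment $l$ with $t_{lj}\ge b$. Indeed, the current horizon of $l$ would then exceed $b$ and so be at most $h_l$, making $\{j,l\}$ a conflict of $h$. By~(\ref{eq:past}), the possible hits are therefore exactly the true tracks laid before time $b$. Hence step~4 gives $j$ the horizon $F_C(h)_j$. All intermediate drawings are contained in $F_C(h)$ and are plane. This proves~(c), and~(a) follows by inspection of the four steps.
\end{proof}

\subsection{The potential}

The \emph{active events} of a call are the times
\[ Y=\{t_{ij}\in I:\ \{i,j\}\text{ is a conflict of }e\}, \]
and its \emph{potential} is $\Phi=\log(1+|Y|)$. Every conflict of $e$ contributes one or two active events. Write $Y=Y_1\cup Y_2$, where $Y_1$ comes from the mixed conflicts and $Y_2$ from the probe conflicts.

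A number is \emph{balanced} for a finite set if at most three quarters of the set is smaller and at most three quarters is larger. Let $D=\lceil\log_{8/7}r^2\rceil$.

\begin{lemma}\label{lem:depth}
Suppose every execution of step~3 uses a balanced splitter for each nonempty set among $Y_1,Y_2$. Then no call at depth $D$ reaches step~3.
\end{lemma}
\begin{proof}
Consider a child call, with interval $I'$, drawing $e'$, and active events $Y'$. By Lemma~\ref{lem:correct}(a) and~(\ref{eq:e}), we have $e'_i\le e_i$ for all $i$. So every conflict of $e'$ is a conflict of $e$, and $Y'\subseteq Y\cap I'$.

For each splitter $m$, the interval $I'$ lies in $(-\infty,m)$ or in $[m,\infty)$. Since $|Y|\ge16$ in step~3,
\[ |Y'|\le(\tfrac34|Y_1|+1)+(\tfrac34|Y_2|+1)\le\tfrac78|Y|. \]
Thus the potential drops by $\Omega(1)$ at each level. The root has $|Y|<r^2$, so a call at depth $D$ has $|Y|\le1$.
\end{proof}

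From now on, the algorithm \emph{aborts} if a call at depth $D$ reaches step~3. Consequently, every checkpoint set has at most $2D+1$ elements. Also, any given time belongs to the intervals of at most $D+1$ calls, since intervals at the same depth are disjoint.

\subsection{Charging the work to crashes}

The next lemma holds for all choices of splitters, including those of an aborted run.

\begin{lemma}\label{lem:charge}
There are $O(rD)$ calls, and the sum of $|S|$ over all calls is $O(rD)$. There are $O(rD^2)$ advances.
\end{lemma}
\begin{proof}
Let $B$ be the total number of blockings. Each recall comes with a blocking, so $\sum|S|\le2B$. A call that reaches step~3 has $S\ne\emptyset$, so there are at most $1+3B$ calls.

To bound $B$, suppose $i$ is blocked by $j$ in a call with interval $I=[a,b)$. If $\delta_i\in I$, we charge the blocking to $i$. Each motorcycle receives at most $D+1$ such charges.

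Otherwise $t_{ij}<b\le\delta_i$, so $\delta_j\le t_{ji}$ by~(\ref{eq:disjoint}). The segment of $j$ was hit, so its horizon exceeded $t_{ji}\ge\delta_j$. Thus $j$ is alive, $t_{ji}\ge a$, and $j$ is recalled. If $\delta_j\in I$, we charge the blocking to $j$. Again each motorcycle receives at most $D+1$ such charges.

In the remaining case,
\begin{equation}\label{eq:over}
 b\le\delta_j\le t_{ji}<g_j .
\end{equation}
We show that, for fixed $j$, this happens in $O(D)$ calls.

First, $g_j$ has only $O(D)$ possible values. It is a checkpoint, so it is either $\infty$ or a splitter of an ancestor call. The interval of that ancestor contains $a$ and $g_j$, and hence contains $\delta_j$. At most $D+1$ calls have this property, and each has at most two splitters.

Second, no value of $g_j$ occurs twice. During the recursive calls of the call for $I$, the horizon of $j$ is at most $b\le\delta_j$ by Lemma~\ref{lem:correct}(a). So~(\ref{eq:over}) cannot hold for $j$ in a descendant. In any call that starts after the call for $I$ returns, the horizon of $i$ is at least $b>t_{ij}$. Because the drawing is plane, the horizon of $j$ is then at most $t_{ji}<g_j$. We conclude that $B=O(rD)$.

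To count advances, let $\varphi_i$ be the number of current checkpoints that exceed $h_i$, or $0$ once the crash of $i$ has been found. Initially $\varphi_i=1$, and each advance of $i$ decreases it by one. It increases only in the following situations:
\begin{itemize}
\item by at most $2$, when $i\in S$ and splitters are added;
\item by at most $2D+1$, when $i$ is recalled;
\item by at most $2D+1$, when the horizon of $i$ is lowered in step~2.
\end{itemize}
The last situation involves at most $30$ motorcycles per call. The total increase is $O(BD+D)=O(rD^2)$.
\end{proof}

For each checkpoint we keep a doubly linked list of the motorcycles with that horizon. Step~1 sorts one such list, and each of its members either advances or is blocked. By Lemma~\ref{lem:charge}, steps 1, 2, and~4 use $O(r\log^2r)$ shots and updates in total, plus $O(r\log^3r)$ other time.

\section{Splitting the Active Events}\label{sec:split}

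It remains to find balanced splitters for $Y_1$ and $Y_2$ in time nearly proportional to $|S|$. The \emph{median} of a weighted set means an element with at most half of the weight strictly on either side.

\subsection{Probe conflicts}

The probes are given explicitly, so here we can use fresh random choices in every call.

\begin{lemma}\label{lem:probe}
For any constant $c$, in $O(|S|\log^3r)$ time we can either determine that $Y_2$ is empty or return an element of $Y_2$ that is balanced with probability at least $1-r^{-c}$.
\end{lemma}
\begin{proof}
Let $s=|S|$, and let $X\le s^2$ be the number of probe conflicts, so $|Y_2|=2X$. One sweep decides whether $X=0$. Assume $X>0$ and put $M=40000$.

A \emph{trial} proceeds as follows. For $k=0,1,\ldots,\lceil\log_2s\rceil$, keep each probe independently with probability $p=2^{-k}$, and apply Lemma~\ref{lem:BO} with $z=40Ms$. Stop at the first $k$ for which there are at most $z$ crossings, and output the median of their event times. If this produces no value, output any element of $Y_2$. A trial takes $O(s\log^2r)$ time.

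If $X<Ms$, the trial stops at $k=0$ and outputs the exact median. Otherwise let $k^*$ be the largest $k$ with $2^{-k}X\ge Ms$. At $k^*$ the expected number of crossings is $p^2X<2Ms$. By Markov's inequality, the trial stops at some $k\le k^*$ with probability at least $0.95$.

Fix $k\le k^*$ and a subset $U\subseteq Y_2$. Let $Z$ be the number of events of $U$ whose two probes are kept. Its mean is $p^2|U|$. Each crossing carries two events and shares a probe with fewer than $2s$ other crossings, so
\[ \operatorname{Var}Z\le4p^2X+8p^3sX. \]
By Chebyshev's inequality, $Z$ deviates from its mean by more than $p^2|Y_2|/20$ with probability at most
\[ \frac{400}{p^2X}+\frac{800s}{pX}\le\frac{1200s}{pX}. \]
The last step uses $X\le s^2$ and $pX\ge s$. Summed over all $k\le k^*$, this probability is at most $2400/M$.

Apply the bound to three sets: $Y_2$, its $\lfloor3|Y_2|/4\rfloor+1$ smallest elements, and its $\lfloor3|Y_2|/4\rfloor+1$ largest elements. If none of them deviates, each of the last two contains more than half of the sampled events, since $0.7>1.05/2$. The sample median then lies in both, and so is balanced. A trial thus fails with probability at most $0.05+7200/M<1/4$.

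Run $O(\log r)$ independent trials and return the median of their outputs. The balanced numbers form an interval, so the result is balanced whenever a majority of the trials succeed. A Chernoff bound completes the proof.
\end{proof}

\subsection{Mixed conflicts}

We cannot afford to resample the whole drawing in each call. Instead we choose one family of samples at the start. Let $L=\lceil\log_2r\rceil$. Give each motorcycle an independent \emph{height} in $\{0,\ldots,L\}$, which is at least $k$ with probability $2^{-k}$. Let $R_k$ be the set of motorcycles of height at least $k$.

Besides the ray shooting structure for the whole drawing, keep one for each height, storing the motorcycles of exactly that height. Every update then touches two structures.

The drawing evolves in a way that depends on the heights, so we must show that the samples remain accurate. Define the \emph{address} of a call to be the list, over its proper ancestors, of the splitters chosen and the index of the child taken.

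\begin{lemma}\label{lem:address}
The input and the address of a call determine its arguments $(a,C)$, its drawing $h^1$, and its set $S$. Over all possible runs there are $2^{O(\log^2r)}$ addresses.
\end{lemma}
\begin{proof}
Step~1 is deterministic, so $h^1$ and $S$ are determined by $(a,C)$ and the drawing on entry. By Lemma~\ref{lem:correct}(b), the first child is entered with $h^1$, and the $(u+1)$-st child is entered with $F_{C_u}(h^1)$. These drawings depend only on the input, on $h^1$, and on $C$ and the splitters. They do not depend on the choices made inside earlier children. The first claim follows by induction on the depth.

An address has at most $D$ entries, each with at most $3(r^2+1)^2$ possible values. This gives the second claim.
\end{proof}

\begin{lemma}\label{lem:mixed}
There is a procedure that uses $O(|S|\log^2r)$ shots and $O(|S|\log^2r)$ other time per call, with the following guarantee. With probability at least $3/4$ over the heights, it returns a balanced element of $Y_1$ in every call of every run in which $Y_1\neq\emptyset$.
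\end{lemma}
\begin{proof}
Let $K=\lceil c_0\log_2^2r\rceil$ for a sufficiently large constant $c_0$. For $i\in S$, let $N_i$ be the set of motorcycles whose segment in $h^1$ meets the probe of $i$. Each $j\in N_i$ contributes the event $t_{ij}$ to $Y_1$, and also contributes $t_{ji}$ if $t_{ji}\in I$. Every element of $Y_1$ arises exactly once in this way, so $\sum_i|N_i|\le|Y_1|$.

For each $i\in S$, list the members of $N_i$ of height $L$, then those of height $L-1$, and so on. Stop as soon as more than $K$ have been found. This takes $O(K+L)$ shots. It yields the smallest $k_i$ with $|N_i\cap R_{k_i}|\le K$, together with the set $N_i\cap R_{k_i}$. Give weight $2^{k_i}$ to each event contributed by a member of this set. Return the weighted median $m$ of these events over all $i\in S$. If some $k_i$ does not exist, or if no event is sampled although $Y_1\ne\emptyset$, abort.

For the analysis, fix an address and $i\in S$. By Lemma~\ref{lem:address}, $N_i$ is now a fixed set. For $\tau\in\T\cup\{\infty\}$, consider the sets
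\[ A_\tau=\{j\in N_i:t_{ij}<\tau\},\qquad A'_\tau=\{j\in N_i:t_{ji}\in I,\ t_{ji}<\tau\}. \]
Let $A$ be one of these sets, and let $k\le L$ satisfy $\mu_k:=2^{-k}|N_i|\ge K/4$. By a Chernoff bound,
\begin{equation}\label{eq:chernoff}
\bigl|\,2^k|A\cap R_k|-|A|\,\bigr|\le|N_i|/40
\end{equation}
fails with probability at most $2e^{-\Omega(K)}$. There are $2^{O(\log^2r)}$ choices of the address, $i$, $A$, and $k$. For large enough $c_0$, all these inequalities hold simultaneously with probability at least $3/4$. Assume that they do.

If $|N_i|\le K$, then $k_i=0$ and~(\ref{eq:chernoff}) is trivially true for $k=k_i$. Otherwise choose $k^*\le L$ with $K/4\le\mu_{k^*}<K/2$. Applying~(\ref{eq:chernoff}) to $A_\infty=N_i$ gives $|N_i\cap R_{k^*}|\le K$. Hence $k_i\le k^*$, and~(\ref{eq:chernoff}) again holds for $k=k_i$.

Summing over $i\in S$, we find that for every $\tau$ the sampled weight below $\tau$ is within $|Y_1|/20$ of the number of elements of $Y_1$ below $\tau$. In particular, the total weight lies between $0.95|Y_1|$ and $1.05|Y_1|$. So at most $(0.525+0.05)|Y_1|$ elements are smaller than $m$. Taking the difference of two prefixes, at most $(0.525+0.1)|Y_1|$ elements are larger than $m$. Thus $m$ is balanced.
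\end{proof}

\paragraph{Remark.}
Step~4 undoes every recall that the true tracks do not justify. This is what makes Lemma~\ref{lem:address} possible. Without it, the drawing could remember all earlier splitters, and the union bound would be too large.

\subsection{Motorcycle graphs in a simple polygon}

\begin{theorem}\label{thm:main}
Given $r\le n$ motorcycles in general position that start on the boundary of a simple polygon with $n$ vertices, we can compute their motorcycle graph in $O(n\log^3n+r\log^5n)$ expected time.
\end{theorem}
\begin{proof}
Run $\Adv(0,\{\infty\})$, choosing the splitters by Lemmas~\ref{lem:probe} and~\ref{lem:mixed}. If the run aborts, start again with new random choices. By Lemma~\ref{lem:correct}, a completed run gives the correct crash times. The track that each motorcycle crashes into is recorded in step~2.

A run makes $O(r\log r)$ calls by Lemma~\ref{lem:charge}. With a large enough constant $c$ in Lemma~\ref{lem:probe}, all its splitters for probe conflicts are balanced with probability at least $3/4$. Together with Lemmas~\ref{lem:mixed} and~\ref{lem:depth}, this shows that a run completes with probability at least $1/2$.

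A run builds $L+2$ ray shooting structures, in $O(n\log^3n)$ time. Since $\sum|S|=O(r\log r)$, it then uses $O(r\log^3r)$ shots and updates, and $O(r\log^4r)$ other time. Each shot or update costs $O(\log^2n)$.
\end{proof}

\section{Variants}\label{sec:var}

We used the simplicity of $P$ only to implement shots and updates. For a polygon with holes, we restore connectivity by the standard device of a spanning tree with low crossing number, as earlier work on the problem also does~\cite{CV,VY}.

\begin{corollary}\label{cor:holes}
If the polygon has $\eta$ holes, the motorcycle graph can be computed in $O(\sqrt{\eta+1}\,(n\log^3n+r\log^5n))$ expected time.
\end{corollary}
\begin{proof}
Choose a generic point on each of the $\eta+1$ boundary components. In $O((\eta+1)^{1+\eps})$ time, we can connect these points by a straight-line spanning tree such that every line crosses $O(\sqrt{\eta+1})$ tree edges~\cite{Mat92}.

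Add this tree to each ray shooting structure, subdividing edges at all crossings. The subdivision is connected and has $O(n\sqrt{\eta+1})$ edges. Its initial crossings can be found by Lemma~\ref{lem:BO}. A shot passes through the tree edges that it meets, and an update inserts or deletes a segment one piece at a time. Each is therefore simulated by $O(\sqrt{\eta+1})$ operations of Lemma~\ref{lem:GT}. The rest of the proof of Theorem~\ref{thm:main} is unchanged.
\end{proof}

\section{Applications}\label{sec:app}

A polygon induces one motorcycle for each reflex vertex. It starts at that vertex and has the velocity of the vertex in the shrinking process. We say that the polygon is in \emph{general position} if it is nondegenerate in the sense of~\cite{CMV} and its motorcycles satisfy the assumption of Section~\ref{sec:prelim}. In particular, no two motorcycles reach the same point at the same time. As usual for this problem, the real RAM may take square roots to obtain the velocities.

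\begin{theorem}[Cheng, Mencel, and Vigneron~\cite{CMV}]\label{thm:CMV}
Given a nondegenerate polygon with $n$ vertices, possibly with holes, together with its induced motorcycle graph, the straight skeleton can be computed in $O(n\log^2n)$ time.
\end{theorem}

\begin{corollary}
The straight skeleton of a polygon in general position with $n$ vertices can be computed
\begin{enumerate}
\item[(a)] in $O(n\log^5n)$ expected time if the polygon is simple;
\item[(b)] in $O(n\sqrt{\eta+1}\log^5n)$ expected time if it has $\eta$ holes.
\end{enumerate}
\end{corollary}
\begin{proof}
Compute the induced motorcycle graph by Theorem~\ref{thm:main} or Corollary~\ref{cor:holes}. If there is at most one reflex vertex, compute it directly in $O(n)$ time. Then apply Theorem~\ref{thm:CMV}.
\end{proof}

\section{Final Remarks}

We have not tried to minimize the number of logarithmic factors. It remains open whether $O(n\log n)$ time is achievable, and whether near-linear time is achievable deterministically.

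Our result needs general position. In a degenerate polygon, a simultaneous collision can launch a new motorcycle. The active events of a child call then need not be active in its parent, and the proof of Lemma~\ref{lem:depth} no longer applies. For bounded precision, Vigneron and Yan~\cite{VY} do handle this case.

Finally, we do not improve the exponent $4/3$ for motorcycles that start at arbitrary points of the plane. Our algorithm needs no halving queries there either, and it makes only $O(r\log^3r)$ shots and updates. The remaining obstacle is dynamic ray shooting among disjoint segments that are not attached to a common boundary.

\end{document}
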